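\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf The whole unstable spectrum\\ of small Stokes waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
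We determine the whole unstable $L^2(\bR)$ spectrum of the two-dimensional gravity water waves equations in deep water, linearized at a Stokes wave of small amplitude $\e$. It consists of the Benjamin--Feir figure ``8'' and of a sequence of isolas indexed by $p\ge2$, under a smallness condition on $\e$ which does not depend on $p$. For $p\ge3$ the $p$-th isola has growth rate $\sqrt{p^2-1}\,\e^{p+2}/(4\,p!)$ to leading order. Every small Stokes wave has infinitely many isolas, and all but countably many of these waves have all of them. The proof conjugates the eigenvalue problem to Hill's equation, up to a nonlocal term whose effect on the $p$-th isola is super-exponentially small in $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Stokes waves \cite{St} are the periodic traveling solutions of the gravity water waves equations. Their instability under long wave perturbations was predicted by Benjamin and Feir \cite{BF}. It was proved by Bridges and Mielke \cite{BrM} in finite depth and by Nguyen and Strauss \cite{NS} in deep water. Berti, Maspero and Ventura \cite{BMV1} then showed that, in deep water, the unstable spectrum near the origin is a closed figure ``8''. Far from the origin, the computations of Deconinck and Oliveras \cite{DO} display small ovals of unstable spectrum, called isolas, and led to the conjecture that there are infinitely many of them. To our knowledge, in deep water only the first one has been proved to exist \cite{BMV2}.

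In mathematical terms, one linearizes the equations at a $2\pi$-periodic Stokes wave of amplitude $\e$, in the frame of the wave. The result is a system $h_t=\cL_\e h$ with periodic coefficients, see \eqref{Leps}. The problem is to find the points of the $L^2(\bR)$ spectrum $\spec(\cL_\e)$ which lie off the imaginary axis. The main theorem of \cite{BMV1} finds those near $0$. We find all of them.

\begin{teo}\label{thm:main}
There exist $\e_1,C>0$ such that, for every $\e\in(0,\e_1)$,
\begin{equation}\label{whole}
\spec(\cL_\e)\setminus\im\bR=\Big(\mathcal B\cup\bigcup_{p\ge2}\big(I_p\cup\overline{I_p}\big)\Big)\setminus\im\bR ,
\end{equation}
where $\mathcal B$ is the Benjamin--Feir figure ``8''. Each $I_p$ has a center $\im\omega_p$, with $\omega_p=\frac{p^2-1}4+O(p^2\e^2)$, and a half-width $0\le b_p\le(C\e)^{p+2}$. If $b_p=0$ then $I_p=\{\im\omega_p\}$. If $b_p>0$ then $I_p$ is a simple closed curve, approximated with relative error $O(\e^2)$ by the ellipse
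$$(\Re\lambda)^2+p^{-2}(\Im\lambda-\omega_p)^2=b_p^2 .$$
Moreover:
\begin{itemize}
\item[(i)] $b_2=\frac{37\sqrt3}{512}\e^4+o(\e^4)$ as $\e\to0$, and
\begin{equation}\label{bp}
\Big|\,b_p-\frac{\sqrt{p^2-1}}{4\,p!}\,\e^{p+2}\Big|\le(C\e)^{p+4}\qquad\forall p\ge3 .
\end{equation}
\item[(ii)] For every $\e\in(0,\e_1)$ one has $0<\limsup_{p\to\infty}b_p^{1/p}\le C\e$. In particular $b_p>0$ for infinitely many $p$.
\item[(iii)] For every $\e\in(0,\e_1)$ outside a countable set, $b_p>0$ for all $p\ge2$.
\item[(iv)] $\max\{\Re\lambda:\lambda\in\spec(\cL_\e)\}=\frac12\e^2+O(\e^3)$, and the maximum is attained on $\mathcal B$.
\end{itemize}
\end{teo}

Some comments are in order.

1. The threshold $\e_1$ and all the constants are independent of $p$. This is what allows \eqref{whole} to exclude any other unstable spectrum. By (iv), Benjamin--Feir is the dominant longitudinal instability of a small Stokes wave in deep water.

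2. Berti, Corsi, Maspero and Ventura \cite{BCMV} proved that, at any finite depth outside a discrete set depending on $p$, the $p$-th isola exists and has size $\e^p$. They showed that its leading coefficient tends to $0$ in the deep water limit. They conjectured that at degenerate depths the isola still exists, with size $\e^{p+2}$. Formula \eqref{bp} proves this in infinite depth, for every $p$ and with an explicit constant.

3. In \cite{BCMV} the admissible amplitude depends on $p$, so one obtains arbitrarily many isolas by taking smaller and smaller waves. Items (ii) and (iii) give infinitely many isolas for one fixed wave.

4. The figure ``8'' is taken from \cite{BMV1}. The value of $b_2$ is due to \cite{BMV2}, where the error is $O(\e^5)$. We recover it by a short computation, which is an independent check of our method. Formal expansions for $p=2,3$ were obtained by Creedon, Deconinck and Trichtchenko \cite{CDT}.

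5. We do not know whether the exceptional set in (iii) is empty.

\smallskip
The proofs in \cite{BMV1,BMV2,BCMV} expand Kato's spectral projectors around one collision of eigenvalues at a time. The same locality in $p$ is present in the work on the first isola in finite depth \cite{HY} and with vorticity \cite{HHY}. Transverse perturbations, which we do not consider, are studied in \cite{BMR}. We use instead a change of variables which treats all the collisions together.

Two earlier works are close to this idea. Hasselmann \cite{Has} argued formally that short waves on a Stokes wave obey an equation of Hill's type up to a correction term, and predicted instabilities of size $O(\e^p)$. He and Cao \cite{HC} compare $\cL_\e$ with the differential operator obtained by replacing $|D|$ with $D$. They use a coordinate of constant transport speed, the coefficient called $\kappa$ below, and a cancellation of its highest harmonics. Their results concern simple, purely imaginary, co-periodic eigenvalues.

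We also borrow the following tools. The grading of Taylor coefficients by their highest harmonic comes from \cite{BCMV}, and the values of the top coefficients of the Stokes wave are classical \cite{Wil}. Identity \eqref{euler} is the steady case of the form of Euler's equation used by Wu \cite{Wu}. The two-mode reduction of Hill's operator in weighted norms follows \cite{KM,Po}. The proof of (ii) is inspired by the link between gap decay and analyticity of the potential \cite{Tr}.

\section{The complete unstable spectrum}\label{sec:2}

\noindent{\bf The Stokes waves.}
We set gravity equal to $1$ and recall the setting of \cite[Section 2]{BMV1}. The Stokes waves form an analytic family, with even profile $\eta_\e=\e\cos x+O(\e^2)$ and speed $c=1+\frac12\e^2+O(\e^3)$. We take $\e$ to be the coefficient of $\cos x$ in $\eta_\e$. By uniqueness of the bifurcating branch, $\eta_{-\e}(x)=\eta_\e(x+\pi)$ and $c$ is even in $\e$. If $(V,B)$ is the fluid velocity at the surface, the dynamic boundary condition reads
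\begin{equation}\label{bern}
(V-c)^2+B^2+2\eta_\e=c^2 .
\end{equation}
Let
$$Z(x)=X(x)+\im Y(x)=x+\im\sum_{m\ge0}a_me^{-\im mx},\qquad Y=\eta_\e\circ X,\quad a_m\in\bR,$$
be the boundary value of the conformal map from the lower half-plane onto the fluid. The function $Y$ is analytic in $\e$ with values in $H^s(\bT)$, for any fixed $s$. In the moving frame the complex potential is $-c$ times the conformal variable, so
\begin{equation}\label{vel}
(V-c-\im B)\circ X=-c/Z' .
\end{equation}

\noindent{\bf The linearized operator.}
With $D=-\im\pa_x$, the operator studied in \cite{BMV1} is
\begin{equation}\label{Leps}
\cL_\e=\begin{bmatrix}\pa_x\circ q&|D|\\-A&q\pa_x\end{bmatrix},\qquad
q=\frac{c-V\circ X}{X'},\quad A=\frac{1+((V-c)B_x)\circ X}{X'} .
\end{equation}
The functions $q,A$ are even; they are called $1+p_\e$ and $1+a_\e$ in \cite{BMV1}. By Bloch--Floquet theory, $\spec(\cL_\e)$ is the union over $\mu\in\bR$ of the spectra of $\cL_{\mu,\e}=e^{-\im\mu x}\cL_\e e^{\im\mu x}$, acting in $L^2(\bT,\bC^2)$ with domain $H^1$. These spectra are discrete and $1$-periodic in $\mu$. By reversibility they are invariant under $\lambda\mapsto-\bar\lambda$. By reality, $\spec(\cL_{-\mu,\e})=\overline{\spec(\cL_{\mu,\e})}$.

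We always write $\lambda=\im\sigma$, so that instability means $\sigma\notin\bR$. For $\e=0$ the eigenvalues are given by $\sigma=k\pm\sqrt{|k|}$, $k\in\mu+\bZ$. Those with $\sigma\ge0$ are algebraically simple, except when, with $\mu$ taken modulo $1$,
\begin{equation}\label{coll}
(\sigma,\mu)=(0,0)\qquad\text{or}\qquad(\sigma,\mu)=\Big(\frac{p^2-1}4,\frac{(p-1)^2}4\Big),\quad p\ge2 ;
\end{equation}
see \cite[Lemma 1.3]{BMV2}. The collision at the origin is resolved by the following result.

\begin{teo}[{\cite[Theorems 1.1 and 2.3]{BMV1}}]\label{thm:BMV}
For small $\mu,\e\ge0$, the operator $\cL_{\mu,\e}$ has four eigenvalues in a fixed neighborhood of $0$. Two of them are purely imaginary. The other two are
$$\lambda_1^\pm=\tfrac\im2\mu+\im O(\mu\e^2,\mu^2\e,\mu^3)\pm\tfrac\mu8\sqrt{8\e^2(1+O(\e,\mu))-\mu^2(1+O(\e,\mu))},$$
with real remainders. They lie off $\im\bR$ exactly when $0<\mu<\underline\mu(\e)$, where $\underline\mu(\e)=2\sqrt2\,\e(1+O(\e))$.
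\end{teo}

The figure $\mathcal B$ is the set of the $\lambda_1^\pm$, $0\le\mu\le\underline\mu(\e)$, together with their conjugates. Our complete result also locates the unstable Floquet exponents.

\begin{teo}[Complete unstable spectrum]\label{thm:full}
Let $0<\e<\e_1$. For each $p\ge2$ there are real numbers $\omega_p$, $b_p$ with the properties listed in Theorem \ref{thm:main}, a real number $\mu_p=\frac{(p-1)^2}4+O(p^2\e^2)$, and $2\pi$-periodic functions
\begin{equation}\label{param}
\begin{aligned}
\lambda_p(\theta)&=\im\omega_p+b_p\big(\sin\theta+r_1(\theta)\big)+\im\,p\,b_p\big(\cos\theta+r_2(\theta)\big),\\
\mu_p(\theta)&=\mu_p+\tfrac{p^2-1}p\,b_p\big(\cos\theta+r_3(\theta)\big),
\end{aligned}
\end{equation}
where the $r_k$ are real with Lipschitz norm at most $C\e^2$, such that:
\begin{itemize}
\item[(a)] $\lambda_p(\theta)$ is an eigenvalue of $\cL_{\mu_p(\theta),\e}$. It lies off $\im\bR$ if and only if $b_p\sin\theta\ne0$.
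\item[(b)] Let $\lambda\notin\im\bR$ be an eigenvalue of $\cL_{\mu,\e}$ with $\Im\lambda\ge0$. Then either $\lambda\in\mathcal B$, or $\lambda=\lambda_p(\theta)$ and $\mu\equiv\mu_p(\theta)$ modulo $1$, for some $p$ and $\theta$.
\end{itemize}
\end{teo}

The set $I_p$ of Theorem \ref{thm:main} is the image of $\lambda_p$.

\smallskip
\noindent{\bf Notation.} Constants $C$, and those implicit in $O(\cdot)$, do not depend on $\e$, on $p$, or on the integer $n$ introduced below. The letter $r$ denotes a small fixed radius. We write $\langle f\rangle$ for the average, $(\cdot,\cdot)$ for the normalized scalar product of $L^2(\bT)$, $e_j$ for the $j$-th Fourier exponential, and $[\xi^m]f$ for a Taylor coefficient.

\smallskip
\noindent{\bf Ideas and scheme of proof.}
The eigenfunctions which collide at $\sigma=\frac{p^2-1}4$ have positive wavenumbers $\frac{(p\pm1)^2}4$. On positive wavenumbers $|D|=D$, and the eigenvalue problem is an ordinary differential equation. In the travel time of the fluid particles it becomes a self-adjoint Hill equation with spectral parameter $\sigma$, whose only coefficient is $\kappa=A/q$.

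In Section \ref{sec:3} we show that the $p$-th harmonic of $\kappa$ in this variable is $\e^{p+2}/p!$ to leading order. In Section \ref{sec:4} we reduce the full problem to a $2\times2$ matrix, uniformly in $p$. The difference $|D|-D$ acts only on negative wavenumbers, which are about $p^2/4$ harmonics away. It contributes about $(C\e)^{p^2/2}$, and affects the leading term only for $p=2$.

In Section \ref{sec:5} we find the zeros of the determinant of this matrix. We then prove that, if the isolas decayed faster than exponentially, $\sqrt\kappa$ could be continued analytically wherever $\kappa$ can. This is false, because $\kappa$ has a simple complex zero, constructed in Appendix \ref{app}.

\section{The Stokes wave in Lagrangian time}\label{sec:3}

Define $\tau(x)=\int_0^xq^{-1}dx$, so that $\pa_\tau=q\pa_x$, and let $\kappa=A/q$.

\begin{lem}
One has $q=c/|Z'|^2=c-2Y/c$, and
\begin{equation}\label{euler}
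Z_\tau=c/\overline{Z'},\qquad Z_{\tau\tau}+\im=\im\kappa Z_\tau .
\end{equation}
\end{lem}
\begin{proof}
The real part of \eqref{vel} gives $q=c/|Z'|^2$. Hence $Z_\tau=c/\overline{Z'}=(c-V-\im B)\circ X$. Then \eqref{bern} reads $|Z_\tau|^2+2Y=c^2$, which is the second formula for $q$. Its derivative is $\Re[(Z_{\tau\tau}+\im)\overline{Z_\tau}]=0$, so $Z_{\tau\tau}+\im$ is a real multiple of $\im Z_\tau$. Finally $\Im(Z_{\tau\tau}+\im)=1-q(B\circ X)'=AX'=\kappa X_\tau$, which identifies the multiple.
\end{proof}

\noindent{\bf An algebra of periodic functions.}
Put $\xi=\e e^{-\im x}$ and $\chi=\e e^{\im x}$, so that $\e^2=\xi\chi$. Let $\cA$ be the algebra of the families $f_\e(x)=\tilde f(\xi,\chi)$, with $\tilde f$ holomorphic near $0\in\bC^2$. We call $f^\sharp(\xi)=\tilde f(\xi,0)$ the top part of $f$. The map $f\mapsto f^\sharp$ is multiplicative and turns $\pa_x$ into $-\im\xi\pa_\xi$. The algebra $\cA$ is closed under derivatives, averages, zero-average primitives of zero-average elements, and composition with holomorphic functions.

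Any $f\in\cA$ is holomorphic and bounded, uniformly in $\e$, on a strip $|\Im x|\le\log(r/\e)$. Expanding $\tilde f$ in a double series gives
\begin{equation}\label{four}
(f,e_{-m})=\e^m[\xi^m]f^\sharp+O\big((C\e)^{m+2}\big),\qquad m\ge0 .
\end{equation}
Suppose $t=x+g(x)$ with $g\in\cA$ and $\tilde g(0,0)=0$. Then $(\e e^{-\im t},\e e^{\im t})=(\xi e^{-\im\tilde g},\chi e^{\im\tilde g})$ is a local biholomorphism of $\bC^2$ which preserves $\{\chi=0\}$. So $\cA$ is the same in the variable $t$, and top parts transform by the substitution $\e e^{-\im t}=\xi e^{-\im g^\sharp(\xi)}$.

\begin{lem}\label{lem:top}
The functions $Y,q,\kappa$ belong to $\cA$. One has $Z'=G(\xi)$ and $\overline{Z'}=G(\chi)$, where $G(\xi)=1+\xi+O(\xi^2,\e^2\xi)$ is holomorphic in $(\xi,\e^2)$ near $0$, with real coefficients. The function $W=2Y^\sharp$ solves $W=\xi e^W$, and $q^\sharp=1-W$. Moreover
\begin{equation}\label{kappa}
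\kappa=\frac{G(\chi)}c-q\,\frac{\chi G'(\chi)}{G(\chi)}=1+\e^2\kappa_1,\qquad\kappa_1\in\cA,\quad\kappa_1^\sharp=e^W-\tfrac12 .
\end{equation}
\end{lem}
\begin{proof}
Write $Y=\sum_{j\ge1}\e^jY_j$, with $\|Y_j\|_\infty\le C^j$. The identity $|Z'|^{-2}=1-2Y/c^2$ has the form
$$(|D|-1)Y=(c^{-2}-1)Y+\big(\text{terms of degree}\ge2\text{ in }Z'-1,\ \overline{Z'}-1\big).$$
By induction, $Y_j$ is a trigonometric polynomial of degree at most $j$. Since $Y_{-\e}(x)=Y_\e(x+\pi)$, its harmonics have the parity of $j$. Thus $Y\in\cA$, and $a_m/\e^m$ is a holomorphic function of $\e^2$ bounded by $C^{m+1}$. This gives the claims on $G$, and $q\in\cA$.

The top parts of $Z'$ and $\overline{Z'}$ are $1+\xi W'$ and $1$. Hence $q^\sharp=(1+\xi W')^{-1}=1-W$. Since $W=\xi+O(\xi^2)$, this equation integrates to $W=\xi e^W$.

The first formula in \eqref{kappa} follows from \eqref{euler}, because $Z_\tau=c/G(\chi)$ and $\chi_\tau=\im q\chi$. It shows that $\kappa\in\cA$ and $\tilde\kappa(\xi,0)=1$. Since $\kappa$ is even, also $\tilde\kappa(0,\chi)=1$. So $\tilde\kappa-1$ is divisible by $\xi\chi$. Using $c=1+\frac12\xi\chi+\dots$ we find
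$$\xi\kappa_1^\sharp=\pa_\chi\tilde\kappa(\xi,0)=1-\tfrac12\xi-(1-W)=\xi\big(e^W-\tfrac12\big).\qedhere$$
\end{proof}

\noindent{\bf The Liouville variable.} Set
$$\ell=\langle\kappa^{1/2}/q\rangle,\quad\alpha=\langle1/q\rangle,\quad\gamma=\tfrac12\langle\kappa/q\rangle,\quad
t(x)=\frac1\ell\int_0^x\frac{\kappa^{1/2}}q\,dx,\quad\Theta(x)=\frac12\int_0^x\frac\kappa q\,dx .$$
The functions $t-x$, $\tilde\tau=\tau-\alpha t$ and $\tilde\Theta=\Theta-\gamma t$ are real, odd and $2\pi$-periodic. Define the even potential
$$Q(t)=\ell^{-2}\kappa^{1/4}\pa_t^2\kappa^{-1/4}-\tfrac14\kappa=\sum_{m\in\bZ}Q_me^{\im mt},\qquad Q^\circ=Q-Q_0 .$$

\begin{lem}\label{lem:Q}
One has $\ell,\alpha,2\gamma=1+O(\e^2)$ and $t-x\in\cA$, with $(t-x)^\sharp=\im W$. The functions $\tilde\tau$, $\tilde\Theta$ and $Q+\frac14$ belong to $\e^2\cA$. For $p\ge2$,
\begin{equation}\label{Qp}
Q_p=Q_{-p}=\frac{p^2-1}{4\,p!}\,\e^{p+2}+O\big((C\e)^{p+4}\big).
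\end{equation}
\end{lem}
\begin{proof}
The estimates of the averages follow from \eqref{four}. The top part of $t'-1$ is $(1-W)^{-1}-1=\xi W'$, so $(t-x)^\sharp=\im W$. Next, $d\tau/dt=\ell\kappa^{-1/2}$ and $d\Theta/dt=\frac12\ell\kappa^{1/2}$ are constant modulo $\e^2\cA$. This gives the claim on $\tilde\tau$ and $\tilde\Theta$.

On $\{\chi=0\}$ the new variable $\xi_t=\e e^{-\im t}$ equals $\xi e^W=W$. Hence $\kappa_1^\sharp=e^{\xi_t}-\frac12$. Since $Q+\frac14=-\frac14\e^2(\pa_t^2+1)\kappa_1$ modulo $\e^4\cA$, formula \eqref{Qp} follows from \eqref{four} in the variable $t$.
\end{proof}

The last property of the wave that we need is proved in Appendix \ref{app}.

\begin{lem}\label{lem:zero}
For every small $\e>0$, the function $\tau\mapsto\kappa$ continues analytically along a path in $\bC$ which starts at $0$ and ends at a simple zero of the continuation.
\end{lem}

\section{Matrix representation of the eigenvalue problem}\label{sec:4}

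\subsection{Localization of the unstable eigenvalues}

\begin{lem}\label{lem:strip}
Every eigenvalue of $\cL_{\mu,\e}$ satisfies $|\Re\lambda|\le C\e$.
\end{lem}
\begin{proof}
Let $(u,v)$ be the eigenfunction multiplied by $e^{\im\mu x}$, and put $w=qu$. Then
\begin{equation}\label{sys}
\lambda w=qw'+q|D|v,\qquad\lambda v=-\kappa w+qv' .
\end{equation}
Let $\mathcal E=(\kappa w/q,w)+(|D|v,v)$. Pair the two equations with $\kappa w/q$ and $|D|v$ respectively, and add the real parts:
$$\mathcal E\,\Re\lambda=-\tfrac12(\kappa'w,w)+\Re(qv',|D|v).$$
Split $v=v_++v_-$ according to the sign of the wavenumber $k\in\mu+\bZ$. Since $|D|v=-\im(v_+'-v_-')$, the last term is at most $2|(qv_+',v_-')|$ in modulus. For $k>0>k'$ we have $|kk'|\le(k-k')|kk'|^{1/2}$. Therefore
$$|(qv_+',v_-')|\le\sum_{m\ge1}m\,|(q,e_m)|\;(|D|v,v)\le C\e\,\mathcal E .$$
Also $\kappa'=O(\e)$, so $\mathcal E|\Re\lambda|\le C\e\mathcal E$. If $\mathcal E=0$, then $w=0$, $v$ is constant and $\lambda=0$.
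\end{proof}

\begin{lem}\label{lem:compact}
Fix $\sigma_{\max},\delta>0$ and let $\e$ be small enough. If $\im\sigma\notin\im\bR$ is an eigenvalue of $\cL_{\mu,\e}$ with $0\le\Re\sigma\le\sigma_{\max}$, then $(\sigma,\mu)$ is within distance $\delta$ of one of the points \eqref{coll}, with $\mu$ taken modulo $1$.
\end{lem}
\begin{proof}
Otherwise, by Lemma \ref{lem:strip}, there are counterexamples with $\e_k\to0$ and $(\sigma_k,\mu_k)\to(\sigma,\mu)\in\bR^2$. The distinct eigenvalues $\im\sigma_k$ and $\im\bar\sigma_k$ both tend to $\im\sigma$. Since $\cL_{\mu_k,\e_k}\to\cL_{\mu,0}$ in norm from $H^1$ to $L^2$, the limit $\im\sigma$ is a multiple eigenvalue of $\cL_{\mu,0}$. So $(\sigma,\mu)$ is one of the points \eqref{coll}, a contradiction.
\end{proof}

\subsection{Conjugation to Hill's equation}

Let $D_\tau=qD$. Eliminating $w$ from \eqref{sys} gives
$$(D_\tau-\sigma)\kappa^{-1}(D_\tau-\sigma)v=q|D|v .$$
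For $n\in\bZ$ and $(\sigma,\mu)\in\bC^2$, we define on periodic functions
$$\cP_n=q^{-1}\big(q(D+\mu)-\sigma\big)\kappa^{-1}\big(q(D+\mu)-\sigma\big)-(D+\mu)+2(D+\mu)\mathbf 1_{D+n<0}.$$
If $\mu\in[n,n+1]$, the last two terms add up to $-|D+\mu|$. In that case $\im\sigma$ is an eigenvalue of $\cL_{\mu,\e}$ if and only if $\cP_n$ has a nontrivial kernel in $H^2(\bT)$.

The operator
$$(Mg)(x)=\kappa^{1/4}\exp\big(\im\mu(t-x)+\im\sigma\tilde\tau+\im\tilde\Theta\big)\,g(t(x))$$
maps periodic functions of $t$ to periodic functions of $x$. It is an isomorphism of each $H^k(\bT)$. For an operator depending on $(\sigma,\mu)$ we write $M^\dagger(\sigma,\mu)=M(\bar\sigma,\bar\mu)^*$. Let
$$K=|D+n|^{1/2}\mathbf 1_{D+n<0}\,M,\qquad\Gamma=\frac2\ell\,\frac{D+\mu}{D+n}\,\mathbf 1_{D+n<0},$$
and let $\cD$ be the Fourier multiplier in $t$ with symbol
$$d_j=\ell^{-2}(j+\mu-\alpha\sigma-\gamma)^2+Q_0-\sigma .$$

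\begin{lem}\label{lem:hill}
One has $M^\dagger q^{-1}M=\ell$ and $M^\dagger\cP_nM=\ell\,T_n$, where
$$T_n=\cD+Q^\circ-K^\dagger\Gamma K .$$
\end{lem}
\begin{proof}
The first identity follows from $\kappa^{1/2}q^{-1}dx=\ell\,dt$. Next let $v=e^{\im(\sigma\tau+\Theta)}U$. Since $\Theta_\tau=\kappa/2$,
$$(D_\tau-\sigma)\kappa^{-1}(D_\tau-\sigma)v-D_\tau v=e^{\im(\sigma\tau+\Theta)}\Big(-\pa_\tau\kappa^{-1}\pa_\tau-\frac\kappa4-\sigma\Big)U .$$
Since $\pa_\tau=\ell^{-1}\kappa^{1/2}\pa_t$, the substitution $U=\kappa^{1/4}f$ gives
\begin{equation}\label{liou}
\Big(-\pa_\tau\kappa^{-1}\pa_\tau-\frac\kappa4\Big)\kappa^{1/4}f=\kappa^{1/4}Hf,\qquad H=-\ell^{-2}\pa_t^2+Q .
\end{equation}
Take $f=e^{\im(\mu-\alpha\sigma-\gamma)t}g$, so that $v=e^{\im\mu x}Mg$. We find that the differential part of $\cP_n$, composed with $M$, equals $q^{-1}M(\cD+Q^\circ)$. Now apply $M^\dagger$. The remaining part of $\cP_n$ gives $-\ell K^\dagger\Gamma K$ by the definition of $K$ and $\Gamma$.
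\end{proof}

\subsection{Reduction to two modes}

Fix $p\ge2$. We introduce coordinates $(\rho,\vartheta)$ by
$$\sigma=Q_0+\ell^{-2}\Big(\frac p2+\rho\Big)^2,\qquad\vartheta=\mu-\alpha\sigma-\gamma+\frac p2 .$$
In these coordinates
\begin{equation}\label{dj}
d_j=\ell^{-2}(j+\vartheta+\rho)(j-p+\vartheta-\rho),\qquad
\mu=\Big(\frac{p-1}2+\rho\Big)^2+\rho+\vartheta+O(p^2\e^2).
\end{equation}
The resonant modes are thus $j=0$ and $j=p$. We work on
$$\cU_p=\{(\sigma,\mu)\in\bC^2:\ |\rho|<\delta_p,\ |\vartheta|<2\delta_p,\ |\Im\sigma|<1\},$$
where $\delta_p=\frac3{10}$ for $p>p_1$ and $\delta_p=\delta_*$ for $p\le p_1$. On $\cU_p$ we have $|\sigma|+|\mu|\le Cp^2$ and $|\Im\mu|\le2$.

We call an integer $n$ \emph{admissible} if
$$|n-\tfrac14p^2|\le\delta_1p^2\quad\text{for }p>p_1,\qquad n\le\tfrac14(p-1)^2\le n+1\quad\text{for }p\le p_1 .$$
The constants $\delta_1\le\frac18$, $p_1\ge20$, $\delta_*\le\frac1{20}$ and $\e_1$ are fixed in this order. By \eqref{dj} we may require that $\lfloor\mu\rfloor$ be admissible whenever $(\sigma,\mu)\in\cU_p$ and $\mu$ is real. Every admissible $n$ satisfies $n\ge0$ and $n+1\ge p^2/16$.

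\begin{prop}\label{prop:red}
The constants can be chosen so that the following holds. For every $p\ge2$ and every admissible $n$ there is a symmetric matrix $F^{(n)}=(F^{(n)}_{ij})_{i,j\in\{0,p\}}$, holomorphic on $\cU_p$ and real for real $(\sigma,\mu)$, such that:
\begin{itemize}
\item[(a)] If $\mu\in[n,n+1]$, then $\im\sigma$ is an eigenvalue of $\cL_{\mu,\e}$ if and only if $\det F^{(n)}=0$. If $n-1$ is also admissible, then $F^{(n)}=F^{(n-1)}$ at $\mu=n$.
\item[(b)] $F^{(n)}=F^{\rm loc}-E^{(n)}$, where $F^{\rm loc}$ does not depend on $n$ and
\begin{equation}\label{Fest}
F^{\rm loc}_{jj}=d_j+O(\e^4),\qquad|F^{\rm loc}_{0p}-Q_p|\le(C\e)^{p+4},\qquad|E^{(n)}_{ij}|\le(C\e)^{2n+2+i+j}.
\end{equation}
\item[(c)] On the real points of $\cU_p$, for $0<\e<\e_1$, the matrix $F^{(n)}$ is real analytic in $(\sigma,\mu,\e)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projector on the span of $e_0$ and $e_p$, and let $\Pi'=1-\Pi$. On the range of $\Pi'$, let $\Lambda$ be the multiplier with symbol $|j(j-p)|^{1/2}\ge1$.

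\emph{Step 1: the Hill operator.}
On $\cU_p$ we have $|\vartheta\pm\rho|<\frac9{10}$. By \eqref{dj}, $|d_j|\ge|j(j-p)|/C$ for $j\ne0,p$. Since $Q^\circ=O(\e^2)$, a Neumann series defines $R=(\Pi'(\cD+Q^\circ)\Pi')^{-1}$, with $\|\Lambda R\Lambda\|\le C$. We extend $R$ by zero on the range of $\Pi$.

For $j\in\{0,p\}$ consider the norm $\|g\|_j=\sum_m|(g,e_m)|(r/\e)^{|m-j|}$. By Lemma \ref{lem:Q}, multiplication by $Q^\circ$ has norm $O(\e^2)$ in this norm. Hence $R$ has norm $O(1)$ in it. Put $\phi_j=e_j-RQ^\circ e_j$. Then
\begin{equation}\label{phi}
\phi_j=e^{\im jt}\big(1+O(\e^2)\big)\ \text{ on }|\Im t|\le\log(r/\e),\qquad
(\cD+Q^\circ)\phi_j=\sum_{i\in\{0,p\}}F^{\rm loc}_{ij}e_i ,
\end{equation}
where
$$F^{\rm loc}_{ij}=d_j\delta_{ij}+(Q^\circ e_j,e_i)-(Q^\circ RQ^\circ e_j,e_i).$$
The last term is $O(\e^4(\e/r)^{|i-j|})$. This proves the first two estimates in \eqref{Fest}.

\emph{Step 2: the nonlocal term on analytic functions.}
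Let $j\ge-n/2$, and let $\psi$ be periodic and holomorphic on $|\Im t|\le\log(r/\e)$. We claim that
\begin{equation}\label{Kest}
\|K(e_j\psi)\|\le(C\e)^{n+j+1}\sup|\psi| .
\end{equation}
Indeed, $M(e_j\psi)=e^{\im jx}\Psi(x)$, where
$$\Psi=\kappa^{1/4}\exp\big(\im(\mu+j)(t-x)+\im\sigma\tilde\tau+\im\tilde\Theta\big)\psi(t).$$
We have $|\mu+j|+|\sigma|\le C(n+j+1)$. So, by Lemma \ref{lem:Q}, $|\Psi|\le C^{n+j+1}\sup|\psi|$ on a strip $|\Im x|\le\log(r'/\e)$, with $r'>0$ fixed. For $m\ge1$, the coefficient of $e_{-n-m}$ in $e^{\im jx}\Psi$ is therefore at most $C^{n+j+1}(\e/r')^{n+j+m}\sup|\psi|$. Summing over $m$ with the weight $m^{1/2}$ proves \eqref{Kest}.

\emph{Step 3: a uniform bound.} We claim that
\begin{equation}\label{BS}
\|\Gamma KRK^\dagger\|_{L^2\to L^2}\le\tfrac23\quad\text{on }\cU_p .
\end{equation}
First let $p>p_1$. The constants in this case do not depend on $\delta_1$, $p_1$, $\delta_*$. Since $\Im\sigma$ and $\Im\mu$ are bounded,
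$$\|Mg\|\le C\|g\|,\qquad\|(D+n)Mg\|\le C(p^2\|g\|+\|g'\|).$$
If $g$ has only modes $j\le-n/2\le-p^2/16$, it follows that
$$\|Kg\|^2\le\|Mg\|\,\|(D+n)Mg\|\le C\|g\|\,\|g'\|\le Cp^{-2}\|\Lambda g\|^2 .$$
On the modes $j>-n/2$, the norm of $K$ is at most $(C\e)^{n/2}\le C/p$, by \eqref{Kest}. Hence $\|K\Lambda^{-1}\|\le C/p$. Moreover, by \eqref{dj},
$$\|\Gamma\|\le C(1+|\mu-n|)\le C(p+\e^2p^2+\delta_1p^2).$$
So the norm in \eqref{BS} is at most $C(p^{-1}+\e^2+\delta_1)$. This proves \eqref{BS} for $\delta_1$ small, $p_1$ large and $\e$ small.

Now let $p\le p_1$. Take first $\e=0$ and $(\sigma,\mu)=(\frac{p^2-1}4,\frac{(p-1)^2}4)$. Then $M=1$ and $d_m=(k-\sigma)^2-k$, where $k=m+\mu$. The operator in \eqref{BS} is a multiplier supported on modes with $k\le0$, and its symbol is
\begin{equation}\label{symb}
\frac{2|k|}{(|k|+\sigma)^2+|k|}\le\frac2{4\sigma+1}\le\frac12 .
\end{equation}
The operator $M-1$ is $O(\e)$ from $H^1$ to $L^2$ and bounded on $H^1$. By interpolation it is $O(\e^{1/2})$ from $H^1$ to $H^{1/2}$. So $K\Lambda^{-1}$ is norm continuous in $(\sigma,\mu,\e)$ at this point, and so are $\Gamma$ and $\Lambda R\Lambda$. As only finitely many $p$ and $n$ are involved, \eqref{BS} holds for small $\delta_*$ and $\e$.

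\emph{Step 4: the Schur complement.}
By \eqref{BS}, $\Pi'T_n\Pi'$ is invertible from $\Pi'H^1$ to $\Pi'H^{-1}$. By ellipticity it is also invertible from $\Pi'H^2$ to $\Pi'L^2$. So for $j\in\{0,p\}$ there is a unique $g_j$ with $\Pi g_j=e_j$ and $\Pi'T_ng_j=0$. Explicitly,
$$g_j=\phi_j+RK^\dagger\beta_j,\qquad\beta_j=\Gamma Kg_j=(1-\Gamma KRK^\dagger)^{-1}\Gamma K\phi_j .$$
Define $F^{(n)}_{ij}=(T_ng_j,e_i)$. Then $T_n$ has a nontrivial kernel if and only if $\det F^{(n)}=0$. With Lemma \ref{lem:hill} this gives the first part of (a). The second part holds because $T_n=T_{n-1}$ at $\mu=n$.

Since $R^\dagger=R$, the formula for $g_j$ gives $F^{(n)}=F^{\rm loc}-E^{(n)}$ with
\begin{equation}\label{E}
E^{(n)}_{ij}=\big((1-\Gamma KRK^\dagger)^{-1}\Gamma K\phi_j,\ (K\phi_i)(\bar\sigma,\bar\mu)\big).
\end{equation}
The last estimate in \eqref{Fest} follows from \eqref{phi}, \eqref{Kest}, \eqref{BS} and $\|\Gamma\|\le C(n+1)$.

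\emph{Step 5: symmetry and analyticity.}
For real $(\sigma,\mu)$, the operator $T_n$ is symmetric. It commutes with $g(t)\mapsto\overline{g(-t)}$, because $\kappa,Q$ are even and $t,\tilde\tau,\tilde\Theta$ are odd. So $F^{(n)}$ is real and symmetric at real points, and it is symmetric on $\cU_p$ by analytic continuation.

For (c) we return to the variable $x$. By Lemma \ref{lem:hill}, $v=Mg_j$ and the $j$-th column of $F^{(n)}$ solve
$$\cP_nv-\sum_iF^{(n)}_{ij}\,q^{-1}Me_i=0,\qquad(q^{-1}v,Me_i)=\ell\,\delta_{ij}\quad(i=0,p).$$
The left-hand sides define an operator from $H^2\times\bC^2$ to $L^2\times\bC^2$, which is invertible by Step 4. It is analytic in $(\sigma,\mu,\e)$, since $\cP_n$ and the explicit functions $Me_i$ are. Hence its inverse is analytic too.
\end{proof}

\section{The isolas and proof of the main results}\label{sec:5}

\subsection{Shape of the isolas}

Let $\cV_p$ be the set of $(\sigma,\mu)$ such that $\mu$ is real, $|\Im\sigma|\le\sqrt\e$, and the real point $(\Re\sigma,\mu)$ satisfies $|\rho|\le\frac56\delta_p$ and $|\vartheta|\le\frac53\delta_p$. For $p>p_1$ these two bounds are $\frac14$ and $\frac12$.

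In this subsection $F$ denotes either $F^{(n)}$, for a fixed admissible $n$, or the \emph{true matrix} $F^{(\lfloor\mu\rfloor)}(\sigma,\mu)$. We write $F_+=F_{pp}$, $F_-=F_{00}$ and $h=F_{0p}$. Put
$$\sigma_p=Q_0+\frac{p^2}{4\ell^2},\qquad s=\sigma-\sigma_p,\qquad\nu=\frac{p\vartheta}{\ell^2},\qquad P=\frac{\alpha p}{\ell^2}=p\big(1+O(\e^2)\big).$$
Since $\mu$ is real, $\Im\nu=-P\Im s$. We use on $\cV_p$ the real coordinates
$$y=(y_1,y_2,y_3)=(\Re s,\Re\nu,\Im\nu).$$
In these coordinates $\cV_p$ is a box, $\mu$ depends only on $(y_1,y_2)$, and $\sigma$ is real exactly when $y_3=0$.

By \eqref{Qp} and \eqref{Fest},
\begin{equation}\label{Fpm}
F_\pm=\pm\nu-s+N_\pm,\qquad N_\pm=\ell^2\nu^2/p^2+O(\e^2),\qquad h=O\big((C\e)^{p+2}\big).
\end{equation}
In the variables $(s,\nu)$, the set $\cU_p$ contains a neighborhood of $\cV_p$ of radius independent of $p$. By Cauchy's estimates, the remainders in \eqref{Fpm} obey the same bounds after one or two derivatives. For the true matrix this holds on each slab $n\le\mu\le n+1$, and $F$ and $\pa_{y_3}F$ are continuous across the slabs by Proposition \ref{prop:red}(a).

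Each entry $f$ of $F$ is real at $y_3=0$. So we can write $\Im f=y_3f^I$, where $f^I$ is the average of $\Im\pa_{y_3}f$ over $[0,y_3]$. It follows that
$$F_\pm^I=\pm1+P^{-1}+2p^{-1}\Re\vartheta+O(\e^2),\qquad\text{hence}\quad\pm F_\pm^I\in[\tfrac14,2].$$
The functions $F^I_\pm$ have Lipschitz norm $O(1)$. The functions $h$ and $h^I$ have Lipschitz norm $O(\e^4)$.

\begin{prop}\label{prop:shape}
There is a point $y^*=O(\e^2)$ with $y^*_3=0$ at which $F_+=F_-=0$, and it is the only such point in a ball of radius $C\e^2$. Let $(\omega_p,\mu_p)$ be the corresponding value of $(\sigma,\mu)$, and set
$$h_p=h(y^*)\in\bR,\qquad b_p=|h_p|/\sqrt{p^2-1}.$$
Then there is a curve $(\im\sigma,\mu)=(\lambda_p(\theta),\mu_p(\theta))$ of the form \eqref{param} on which $\det F=0$. It contains all the zeros of $\det F$ in $\cV_p$ with $\sigma\notin\bR$. These are exactly its points with $b_p\sin\theta\ne0$.
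\end{prop}

\begin{proof}
Suppose that $F_+F_-=h^2$ and $y_3\ne0$. Then $F_\pm\ne0$, so $h\ne0$. We can thus write $F_+=hz$ and $F_-=h/z$ with $z\in\bC\setminus\{0\}$. The imaginary parts of these two equations are
\begin{equation}\label{imag}
y_3(F_+^I-h^I\Re z)=\Re h\,\Im z,\qquad y_3(|z|^2F_-^I-h^I\Re z)=-\Re h\,\Im z .
\end{equation}
Adding them gives $|z|^2F_-^I-2h^I\Re z+F_+^I=0$. So $z$ lies on a circle: for some $\theta$,
\begin{equation}\label{circle}
z=z(y,\theta):=\frac{-h^I+e^{\im\theta}\sqrt{(h^I)^2+F_+^I|F_-^I|}}{|F_-^I|}.
\end{equation}
In particular $z^{\pm1}=O(1)$, and so $F_\pm=O(\e^4)$. By \eqref{Fpm} this forces first $\nu=O(\e^2)$ and then $s=O(\e^2)$. Thus $y=O(\e^2)$, and $y$ solves
\begin{equation}\label{fix}
y_2-y_1=\Re(hz-N_+),\qquad-y_2-y_1=\Re(h/z-N_-),\qquad y_3=\frac{\Re h\,\Im z}{F_+^I-h^I\Re z},
\end{equation}
with $z=z(y,\theta)$. Conversely, a solution of \eqref{fix} satisfies both equations \eqref{imag}, by \eqref{circle}. So it satisfies $F_+=hz$ and $F_-=h/z$, and hence $\det F=0$.

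Consider a ball $|y|\le C_1\e^2$, with $C_1$ large and then $\e$ small. On it, the right-hand sides of \eqref{fix} are bounded by $C\e^2$, with $C$ independent of $C_1$, and have Lipschitz constant $O(\e^2)$. By the contraction principle, \eqref{fix} has a unique solution $y(\theta)$ in the ball, and it is an interior point. The same argument, with $h$ replaced by $0$ in the three numerators of \eqref{fix}, gives $y^*$.

Subtracting the two systems, we get
$$|y(\theta)-y^*|\le C|h(y(\theta))|\le C|h_p|+C\e^4|y(\theta)-y^*| .$$
Hence $y(\theta)-y^*=O(|h_p|)$ and $h(y(\theta))=h_p+O(\e^4|h_p|)$. On the ball we also have
$$z=\sqrt{\tfrac{P+1}{P-1}}\;e^{\im\theta}+O(\e^2),$$
and the same estimate holds after differentiating in $\theta$. Inserting these facts in the difference of the two systems gives
\begin{equation}\label{ellipse}
y(\theta)-y^*=\frac{h_p}{\sqrt{P^2-1}}\big(-P\cos\theta,\ \cos\theta,\ P\sin\theta\big)+O(\e^2|h_p|).
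\end{equation}
Subtracting instead the systems for two values of $\theta$ shows that the remainder has Lipschitz constant $O(\e^2|h_p|)$.

Finally,
$$\lambda=y_3/P+\im(\sigma_p+y_1),\qquad\mu=\alpha y_1+\ell^2y_2/p+\text{const}.$$
So \eqref{ellipse} becomes \eqref{param} after replacing $\theta$ by $\pi-\theta$ if $h_p>0$, or by $-\theta$ if $h_p<0$. By the last equation in \eqref{fix}, $y_3(\theta)=0$ if and only if $h_p\sin\theta=0$.
\end{proof}

\subsection{Size of the isolas}

\begin{lem}\label{lem:size}
For the true matrix, and for each admissible $F^{(n)}$,
$$h_2=\frac{111}{512}\e^4+o(\e^4),\qquad\Big|h_p-\frac{p^2-1}{4\,p!}\e^{p+2}\Big|\le(C\e)^{p+4}\quad(p\ge3).$$
\end{lem}
\begin{proof}
By \eqref{Fest}, $h_p=Q_p-E^{(n)}_{0p}(\omega_p,\mu_p)+O((C\e)^{p+4})$. If $n\ge1$, then $|E^{(n)}_{0p}|\le(C\e)^{p+4}$ and the claim follows from \eqref{Qp}. The value $n=0$ is admissible only for $p=2,3$.

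Let $p=3$ and $n=0$. Then $\mu_3=1+O(\e^2)$, and $\pa_\mu E^{(0)}_{03}=O(\e^5)$ by Cauchy's estimate. Since $E^{(0)}=E^{(1)}$ at $\mu=1$, we get
$$E^{(0)}_{03}(\omega_3,\mu_3)=E^{(1)}_{03}(\omega_3,1)+O(\e^7)=O(\e^7).$$

Let $p=2$. Then $n=0$ and $(\omega_2,\mu_2)=(\frac34,\frac14)+O(\e^2)$. By \eqref{phi} and Lemma \ref{lem:Q}, for $j=0,2$,
$$M\phi_j=e^{\im jx}e^{\im(j+1/4)(t-x)}\big(1+O(\e^2)\big)\qquad\text{on }|\Im x|\le\log(r'/\e).$$
Since $(t-x)^\sharp=\im W$, formula \eqref{four} gives
$$K\phi_j=c_j\e^{j+1}e_{-1}+O(\e^{j+2}),\qquad c_j=[\xi^{j+1}]e^{-(j+1/4)W}.$$
By Lagrange inversion, $[\xi^m]e^{aW}=a(a+m)^{m-1}/m!$. Hence $c_0=-\frac14$ and $c_2=-\frac{27}{128}$.

As $\e\to0$, the operator $(1-\Gamma KRK^\dagger)^{-1}\Gamma$ converges in norm to a multiplier, by Step 3 of the proof of Proposition \ref{prop:red}. On $e_{-1}$ we have $k=-\frac34$, so $\Gamma=\frac32$ and the symbol \eqref{symb} equals $\frac12$. The multiplier is therefore $3$ on $e_{-1}$. By \eqref{E},
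$$E^{(0)}_{02}=3c_0c_2\,\e^4+o(\e^4)=\tfrac{81}{512}\e^4+o(\e^4).$$
Since $Q_2=\frac38\e^4+O(\e^6)$, the claim follows.
\end{proof}

Thus $b_2\sim\frac{37\sqrt3}{512}\e^4$. By \eqref{param}, the interval of unstable Floquet exponents has half-length $\sim\frac{111\sqrt3}{1024}\e^4$. Both values agree with \cite[Theorem 1.1]{BMV2}.

\subsection{Infinitely many isolas}

From now on $\omega_p,\mu_p,h_p,b_p$ refer to the true matrix. We use two classical facts from \cite[Chapter 1, Theorem 3, and Appendix E]{PT}, rescaled to an interval of length $L$.

\begin{itemize}
\item[(F1)] Let $f$ solve $-f''+\mathsf Qf=\sigma f$ with $\mathsf Q$ bounded, $f(0)=0$ and $f'(0)=1$. Then, as $|\sigma|\to\infty$,
$$f(L)=\frac{\sin(L\sqrt\sigma)}{\sqrt\sigma}+O\big(|\sigma|^{-1}e^{L|\Im\sqrt\sigma|}\big).$$
\item[(F2)] Let $\omega_p=(\pi p/L)^2+O(1)$, $p\ge1$. Then
$$S(\sigma)=L\prod_{p\ge1}\frac{\omega_p-\sigma}{(\pi p/L)^2}$$
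is entire. On the circles $|\sigma|=((k+\frac12)\pi/L)^2$ it equals $(1+o(1))\sin(L\sqrt\sigma)/\sqrt\sigma$, uniformly as $k\to\infty$. Moreover $|S'(\omega_p)|\ge C^{-1}p^{-2}$ for large $p$.
\end{itemize}

\begin{prop}\label{prop:inf}
For every $\e\in(0,\e_1)$ one has $\limsup_{p\to\infty}|h_p|^{1/p}>0$.
\end{prop}
\begin{proof}
Fix $\e$. Call a sequence \emph{negligible} if it is $O(a^p)$ for every $a>0$. Suppose, by contradiction, that $h_p$ is negligible.

\emph{Step 1: the monodromy is almost scalar.}
At $(\omega_p,\mu_p)$ the matrix $F$ has zero diagonal, so it is negligible. So is $E^{(n)}$, by \eqref{Fest} and $n+1\ge p^2/16$. Hence $F^{\rm loc}$ is negligible.

By \eqref{phi}, the functions $f_j=e^{\im(\vartheta-p/2)t}\phi_j$, $j=0,p$, solve $(H-\omega_p)f_j=0$ up to a negligible right-hand side. They have the same Floquet multiplier $\varkappa_p=e^{2\pi\im(\vartheta-p/2)}$, of modulus one. Their Cauchy data at $t=0$ are $(1+O(\e^2),\mp\frac{\im p}2(1+O(\e^2)))$. The matrix of these data, its inverse, and the fundamental matrix of $H-\omega_p$ on $[0,2\pi]$ are all $O(p)$. By Duhamel's formula, the monodromy matrix of $H-\omega_p$ is $\varkappa_p\mathrm{Id}$ up to a negligible error.

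By \eqref{liou}, the equation $Hf=\sigma f$ is equivalent, for the vector $(U,\kappa^{-1}U_\tau)$ with $U=\kappa^{1/4}f$, to a first order system with period $2\pi\alpha$ in $\tau$. Its fundamental matrix solves
$$\pa_\tau\Phi=\begin{pmatrix}0&\kappa\\-\sigma-\kappa/4&0\end{pmatrix}\Phi,\qquad\Phi(0,\sigma)=\mathrm{Id}.$$
The change of unknowns does not depend on $\sigma$. So $\Phi(2\pi\alpha,\omega_p)-\varkappa_p\mathrm{Id}$ is negligible too.

\emph{Step 2: continuation.}
Let $m(\tau,\sigma)$ be the upper right entry of
$$\Phi(\tau,\sigma)\,\Phi(2\pi\alpha,\sigma)\,\Phi(\tau,\sigma)^{-1},$$
which is the monodromy matrix based at $\tau$. Cover the path of Lemma \ref{lem:zero} by a finite chain of closed discs along which $\kappa$ is holomorphic. The system is linear, so $\Phi$ and $m$ continue along this chain. Dividing the second unknown by $p$ and using Gronwall's inequality gives $|\Phi(\tau,\omega_p)|\le e^{C'p}$ on the discs, with $C'$ independent of $p$. Also $\det\Phi=1$. A scalar matrix has zero upper right entry in every basis. Hence, by Step 1, $m(\tau,\omega_p)$ is negligible, uniformly on the discs.

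\emph{Step 3: interpolation.}
Let $\tau$ be real and $L=2\pi\ell$. The solution with $U=0$ and $\kappa^{-1}U_\tau=1$ at $\tau$ corresponds to the data $f=0$ and $\ell^{-1}f_t=\kappa(\tau)^{1/4}$. By (F1), in the variable $\ell t$,
$$m(\tau,\sigma)=\kappa(\tau)^{1/2}\Big(\frac{\sin(L\sqrt\sigma)}{\sqrt\sigma}+O\big(|\sigma|^{-1}e^{L|\Im\sqrt\sigma|}\big)\Big).$$
The numbers $\omega_p=\sigma_p+O(\e^2)=(\pi p/L)^2+O(1)$, $p\ge2$, are positive and increasing. Put $\omega_1=0$ and define $S$ as in (F2). On the circles of (F2) we have $|\sin(L\sqrt\sigma)|\ge C^{-1}e^{L|\Im\sqrt\sigma|}$, so $m/S\to\kappa(\tau)^{1/2}$ uniformly. Integrating $m/((\sigma+1)S)$ over these circles gives
$$\kappa(\tau)^{1/2}=\frac{m(\tau,-1)}{S(-1)}+\sum_{p\ge1}\frac{m(\tau,\omega_p)}{(\omega_p+1)S'(\omega_p)},\qquad\tau\in\bR .$$
By Step 2 and (F2), the series converges uniformly on each disc of the chain. So $\kappa$ is the square of a holomorphic function along the whole chain, and its zeros have even order. This contradicts Lemma \ref{lem:zero}.
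\end{proof}

\noindent{\sc Proof of Theorems \ref{thm:full} and \ref{thm:main}.}
Apply Proposition \ref{prop:shape} to the true matrix. The expansions of $\omega_p$ and $\mu_p$ follow from $y^*=O(\e^2)$ and \eqref{dj}. The bound $b_p\le(C\e)^{p+2}$ follows from \eqref{Fpm}. Item (a) of Theorem \ref{thm:full} follows from Proposition \ref{prop:red}(a).

For item (b), let $\im\sigma\notin\im\bR$ be an eigenvalue of $\cL_{\mu,\e}$ with $\Re\sigma\ge0$. By Lemma \ref{lem:strip}, $|\Im\sigma|\le\sqrt\e$. Suppose first that $\Re\sigma\ge p_1^2$. Choose $p>p_1$ so that $|\rho|\le\frac14$ at $\Re\sigma$, and shift $\mu$ by an integer so that $|\Re\vartheta|\le\frac12$. Then $(\sigma,\mu)\in\cV_p$. Suppose now that $\Re\sigma<p_1^2$. By Lemma \ref{lem:compact}, after an integer shift of $\mu$, the point $(\sigma,\mu)$ either belongs to some $\cV_p$ or is close to $(0,0)$. In $\cV_p$ we conclude by Proposition \ref{prop:shape}. Near $(0,0)$ we conclude by Theorem \ref{thm:BMV} and the symmetry $\mu\mapsto-\mu$.

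Items (a) and (b), with complex conjugation, give \eqref{whole}. If $b_p>0$, the curve \eqref{param} is, after rescaling the axes, a small Lipschitz perturbation of the unit circle. So it is simple and closed.

Item (i) of Theorem \ref{thm:main} is Lemma \ref{lem:size}. Item (ii) follows from Proposition \ref{prop:inf} and the upper bound on $b_p$.

For (iii), fix $p$ and an admissible $n$. Let $h_{p,n}(\e)$ be the number which Proposition \ref{prop:shape} associates with $F^{(n)}$. The Jacobian of $(F_+,F_-)$ with respect to $(y_1,y_2)$ is invertible at $y^*$. By Proposition \ref{prop:red}(c) and the implicit function theorem, $h_{p,n}$ is real analytic on $(0,\e_1)$. By Lemma \ref{lem:size} it does not vanish identically, so it has at most countably many zeros. By uniqueness of $y^*$, we have $h_p(\e)=h_{p,n}(\e)$ for $n=\lfloor\mu_p\rfloor$. Taking the union of the zero sets over all $p$ and all admissible $n$ proves (iii).

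Finally, by Theorem \ref{thm:BMV}, the maximum of $\Re\lambda$ on $\mathcal B$ is $\frac12\e^2+O(\e^3)$. On all the isolas, $|\Re\lambda|\le C\e^4$. This proves (iv).\qed

\appendix
\section{Proof of Lemma \ref{lem:zero}}\label{app}

Differentiate $q=c+\im(Z-\bar Z)/c$ and use $Z_\tau=c/G(\chi)$ and $\bar Z_\tau=qG(\chi)$. We obtain the closed system
$$\chi_\tau=\im q\chi,\qquad q_\tau=\im\Big(\frac1{G(\chi)}-\frac{q\,G(\chi)}c\Big),$$
which is holomorphic for $|\chi|<r$ and $q\in\bC$. By \eqref{kappa}, $\kappa$ is a holomorphic function of $(\chi,q)$ on the same set. Put $\zeta=1-q$ and
$$J=\frac1{G(\chi)}+\frac{(\zeta-1)G(\chi)}c=\zeta+O\big((|\chi|+\e^2)(1+|\zeta|)\big).$$
Wherever $J\ne0$, we may use $\zeta$ as the independent variable:
\begin{equation}\label{ode}
\frac{d\log\chi}{d\zeta}=\frac{\zeta-1}J,\qquad\frac{d\tau}{d\zeta}=\frac\im J .
\end{equation}
We build the path in three pieces. Below, $o(1)$ refers to $\e\to0$.

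\emph{First piece.} Fix a small $r_0>0$, and move $x$ along the imaginary axis from $0$ to $\im\log(r_0/\e)$. On this segment $q\in\cA$ is holomorphic, real and close to $1$, so $\tau$ is a local coordinate. At the endpoint $\xi=r_0$ and $\chi=\e^2/r_0$. By Lemma \ref{lem:top}, $\zeta$ takes there the real value $\zeta_0=W(r_0)+O(\e^2)\ge r_0/2$.

\emph{Second piece.} Fix $r_*>0$ so small that $\zeta/2\le J\le2\zeta$ for all real $\zeta\ge r_0/2$, all $0\le\chi\le r_*$ and all small $\e$. Solve \eqref{ode} for real $\zeta\ge\zeta_0$. As long as $\chi\le r_*$, we have $|d\log\chi/d\zeta|\le C$, and $d\log\chi/d\zeta\ge\frac14$ when $\zeta\ge2$. Hence $\chi$ reaches $r_*$ at a finite value $\zeta_*$, and
$$\chi\le C\e^2e^{C\zeta}\qquad\text{on }[\zeta_0,\zeta_*].$$
In particular $\zeta_*\to\infty$ as $\e\to0$. The product $\zeta\chi$ is $O(\e^2)$ at $\zeta_0$ and exceeds $1$ at $\zeta_*$. So it equals $1$ at some $\zeta_1\in(\zeta_0,\zeta_*)$. The bound on $\chi$ shows that $\zeta_1\to\infty$ as $\e\to0$.

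\emph{Third piece.} Write $\chi=\zeta_1^{-1}e^\psi$. For complex $|\zeta-\zeta_1|\le4$ and $|\psi|\le5$, we have $\chi=o(1)$, $J\ne0$, and \eqref{ode} reads $d\psi/d\zeta=1+o(1)$. So the solution with $\psi(\zeta_1)=0$ exists on the whole disc $|\zeta-\zeta_1|\le4$, and there $\psi=\zeta-\zeta_1+o(1)$. By \eqref{kappa}, uniformly on this disc,
$$\kappa=\frac{G(\chi)}c+(\zeta-1)\frac{\chi G'(\chi)}{G(\chi)}=1+e^{\zeta-\zeta_1}+o(1).$$
By Rouch\'e's theorem, $\kappa$ has a simple zero near $\zeta_1+\im\pi$. We join $\zeta_1$ to this zero by a segment.

Along the last two pieces $d\tau/d\zeta$ is finite and nonzero. So the three pieces define an analytic continuation in $\tau$, and the zero is simple in the variable $\tau$ as well.\qed

\end{document}
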